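\documentclass[11pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\ve}{\varepsilon}
\newcommand{\ep}{\epsilon}
\newcommand{\vp}{\varpi}
\newcommand{\tp}{\tilde\psi}
\newcommand{\av}{\operatorname{av}}
\newcommand{\CE}{\mathcal E}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CN}{\mathcal N}
\newcommand{\CP}{\mathcal P}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CS}{\mathcal S}
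\newcommand{\CW}{\mathcal W}
\newcommand{\BB}{\mathbf B}
\newcommand{\BG}{\mathbf G}
\newcommand{\bk}{\mathbf k}
\newcommand{\bn}{\mathbf n}
\newcommand{\sr}{\mathsf r}
\newcommand{\se}{\mathsf e}
\newcommand{\sd}{\mathsf d}
\newcommand{\sT}{\mathsf T}

\begin{document}

\title[Water waves near shear flows]{Water waves near monotone shear flows: global solutions and nonlinear inviscid damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study horizontally periodic 2D gravity and capillary gravity water waves of finite depth near a spectrally stable monotone shear flow. Liu and Zeng split the linearized capillary gravity flow into surface waves, which do not decay, and a component which is inviscidly damped. We prove that the damped component persists in the nonlinear free boundary problem. Take any small Gevrey perturbation of the vorticity, of zero mean and supported in the interior. Then there are initial data for the surface such that the solution is global, the surface flattens at a stretched exponential rate, and the vorticity scatters. The velocity converges to a nearby shear flow at the rates $t^{-1}$ horizontally and $t^{-2}$ vertically. The initial data agree to first order with the linear damped subspace. The shear flow need not be close to the Couette flow.
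\end{abstract}
\maketitle

\section{Introduction}

An inviscid incompressible fluid of unit density occupies
\[
\mathcal U_t=\{(x,y)\in\T\times\R\mid -h<y<\eta(t,x)\},\qquad \T=\R/2\pi\mathbb Z,
\]
below the free surface $S_t=\{y=\eta(t,x)\}$. With gravity $g>0$ and surface tension $\sigma\ge0$, its velocity $u$ and pressure $P$ solve
\be\label{E:Euler}
\begin{cases}
\p_tu+u\cdot\nabla u+\nabla P+g\vec e_2=0,\quad \nabla\cdot u=0,&\text{in }\mathcal U_t,\\
\p_t\eta=u_2-u_1\eta_x,\quad P=-\sigma\p_x\big(\eta_x(1+\eta_x^2)^{-1/2}\big),&\text{on }S_t,\\
u_2=0,&\text{on }y=-h.
\end{cases}
\ee
Every shear flow $u=(U(y),0)$, $\eta=0$, is a steady solution. Fix an interval $J=[-h+4d,-4d]$ with $d>0$, and a compact interval $J_0$ in its interior. We assume
\be\tag{\bf H}
U\in\CG^{s_1}([-h,0])\ \text{ for some } s_1\in(0.99,1),\qquad U'>0,\qquad U(0)=0,\qquad \operatorname{supp}U''\subset J_0 .
\ee
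Here $f\in\CG^{s_1}$ means $|\p^nf|\le C^{n+1}(n!)^{1/s_1}$ for all $n$, and $U(0)=0$ fixes the Galilean frame. The question of this paper is whether inviscid damping near such a flow survives both the nonlinearity and the motion of the boundary.

\subsection{Linearization}

Write $\operatorname{curl}u=-U'+\omega$, $b=U'(0)$, $g_k=g+\sigma k^2$, and $p=u\cdot(1,\eta_x)|_{S_t}$. If $(-\psi_y,\psi_x)$ is the perturbation of the velocity, the $k$-th Fourier mode of the linearized system, $k\neq0$, is
\begin{gather}
\p_t\omega_k+ikU\omega_k=ikU''\psi_k,\qquad \p_t\eta_k=ik\psi_k(0),\qquad \p_tp_k=-ikg_k\eta_k,\label{E:lin}\\
\psi_k''-k^2\psi_k=\omega_k,\qquad \psi_k(-h)=0,\qquad \psi_k'(0)=b\eta_k-p_k.\label{E:ell}
\end{gather}
Solutions proportional to $e^{-ikct}$ correspond to solutions of the Rayleigh system
\be\label{E:Ray}
(U-c)(\phi''-k^2\phi)=U''\phi,\qquad \phi(-h)=0,\qquad c^2\phi'(0)=(g_k-bc)\phi(0).
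\ee
For $c\in\mathbb C\setminus U(J)$ let $\mathbf F(k,c)=c^2\phi'(0)-(g_k-bc)\phi(0)$, where $\phi$ solves the ODE with $\phi(-h)=0$ and $\phi'(-h)=1$. Our spectral assumption is the following.

\medskip\noindent({\bf S}) {\it For each integer $k\ne0$, \eqref{E:Ray} has no non-trivial $H^2$ solution with $c\in U(J)$. Moreover $\mathbf F(k,\cdot)$ has exactly two zeros $c^\pm=c^\pm(k)$ in $\mathbb C\setminus U(J)$, and they are real and simple.}

\begin{remark}
For $\sigma>0$, Liu and Zeng \cite[Theorem 1.1(1)]{LZ} showed that {\rm({\bf S})} holds whenever there is no singular mode for any real $k$. It holds for the Couette flow $U=y$ if $\sigma\ge h^3/3$, since then $c^-<-h<0<c^+$. The proof of Lemma \ref{L:Ray} shows that it is automatic for large $|k|$. So, after scaling, it holds for every $U$ in {\rm({\bf H})} and every $\sigma\ge0$ if the horizontal period is short enough.
\end{remark}

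One has $c^\pm\ne0$. Indeed, $c=0$ forces $\phi(0)=0$, and then $f=\phi/U$ satisfies $\int U^2(|f'|^2+k^2|f|^2)=0$. So the solutions $\phi^\pm$ of \eqref{E:Ray} can be normalized by $\phi^\pm(0)=1$. The amplitudes of the two surface waves are
\be\label{E:a}
a_k^\pm=I_k^\pm(\omega_k)-(\phi^\pm)'(0)\,\eta_k-\frac{p_k}{c^\pm},\qquad I^\pm_k(\omega_k)=\int_J\frac{\omega_k\phi^\pm}{U-c^\pm}\,dy .
\ee
The linear flow multiplies $a_k^\pm$ by $e^{-ikc^\pm t}$. Their common kernel is the damped subspace $\mathbf X^c$ of \cite{LZ}. It is a graph over the vorticity: the equations $a_k^\pm=0$ determine $(\eta_k,p_k)$ from $\omega_k$.

\subsection{Backgrounds and motivations}

$\bullet$ {\it Inviscid damping in fixed domains.} Linear damping near general monotone flows in a channel is due to Wei, Zhang and Zhao \cite{WZZ}; see \cite{Jia} for Gevrey spaces. Bedrossian and Masmoudi \cite{BM} proved nonlinear damping near the Couette flow. It was extended to the channel by Ionescu and Jia \cite{IJ1}, and to stable monotone flows in \cite{IJ2,MZ}, with $U''$ and the perturbation supported away from the walls. Recently He, Iyer and Zhao \cite{HIZ} allowed perturbations of the Couette flow which only vanish to infinite order at the walls, and Guo and Luo \cite{GL} treated the infinite channel. For the role of regularity see \cite{LinZ,DM}. In none of these works does the boundary move.

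$\bullet$ {\it Water waves with vorticity.} The closest work is \cite{LZ}. It proves, for $\sigma>0$ and without any support condition, the invariant splitting $\mathbf X^c\oplus\mathbf X^p$ of the linearized flow and the damping on $\mathbf X^c$. The spectrum for $\sigma=0$ is studied in \cite{LZ2}. For the nonlinear problem, long but finite lifespans are known for constant vorticity \cite{IT,BMM} and for small vorticity in 3D \cite{GP}. Global solutions are known for point vortices which travel away from the surface \cite{Su,SSW}. To our knowledge, no nonlinear inviscid damping result was known for \eqref{E:Euler}.

$\bullet$ {\it What can be expected.} Damping cannot hold for all small data, because small periodic traveling waves bifurcate from shear flows \cite{CS,Wa}. The natural nonlinear counterpart of \cite{LZ} is that $\mathbf X^c$ deforms into a family of damped solutions. Shatah and Zeng \cite{SZ} constructed stable manifolds for irrotational capillary waves under an exponential dichotomy. There is no such dichotomy here: the whole spectrum is imaginary and the damping is algebraic.

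\subsection{Main results}

\begin{theorem}\label{T:main}
({\bf Nonlinear inviscid damping.}) Let $g>0$ and $\sigma\ge0$, and assume {\rm({\bf H})} and {\rm({\bf S})}. Fix $s\in[0.99,s_1)$ and $\lambda_*>0$. There exist $\ve_0,c_0>0$ and constants $C_r$, $r\ge0$, with the following property. Let $\omega_0$ be any real function with
\[
\operatorname{supp}\omega_0\subset\T\times J_0,\qquad \int\omega_0\,dxdy=0,\qquad \ve:=\|e^{\lambda_*|\nabla|^s}\omega_0\|_{L^2(\T\times\R)}\le\ve_0 .
\]
Then \eqref{E:Euler} has a smooth solution for all $t\ge0$ with $\omega(0)=\omega_0$. There is also a shear flow $U_\infty$, equal to $U$ outside $J$, with $\|U_\infty-U\|_{C^r}\le C_r\ve$, such that the following hold.
\begin{enumerate}
\item The support of $\omega(t)$ stays in $\T\times J$, and $\|\eta(t)\|_{C^r}\le C_r\ve e^{-c_0t^s}$.
\item $\|u_1-U_\infty\|_{L^\infty(\mathcal U_t)}\le C_0\ve\la t\ra^{-1}$ and $\|u_2\|_{L^\infty(\mathcal U_t)}\le C_0\ve\la t\ra^{-2}$.
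\item There is $\omega_\infty$ such that $\|\omega(t,x+tU_\infty(y),y)-\omega_\infty(x,y)\|_{C^r}\le C_r\ve\la t\ra^{-1}$.
\item At $t=0$, $|a_k^\pm|\le C_0\ve^2$ for all $k\ne0$.
\end{enumerate}
\end{theorem}

\begin{remark}
a.) The initial vorticity is prescribed and the initial surface data are produced by the proof. By (4), the solutions start within $O(\ve^2)$ of $\mathbf X^c$. In particular the surface data are in general of size $\ve$, so they enter at the linear order.\\
b.) The rates in (2) are those of the linear theory.\\
c.) We do not prove that the surface data are unique. The range of $s$ is not optimized, and is smaller than the range $s\ge\frac12$ known in a fixed channel.
\end{remark}

\subsection{Outline of the proofs}

We solve the vorticity forward from $t=0$ and the amplitudes $a_k^\pm$ backward from a large time $T_*$, as in the Lyapunov--Perron method. The missing dichotomy is supplied by regularity. A Gevrey weight which is constant along the sheared motion equals about $e^{\lambda(t|k|)^s}$ on the surface. In this norm the surface waves grow at a rate $\gtrsim t^{s-1}$.

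This rate is too weak to absorb errors which are merely of size $\ve$, so we need a proof of damping which gains powers of $t$. On each interval $[T,4T]$ we freeze the mean flow and allow a high norm to grow by $\exp(CT^{2s-1})$. Since $u\cdot\nabla\omega=\operatorname{curl}\operatorname{div}(u\otimes u)$ and the velocity perturbation is $O(T^{-1})$, the stream function in the high norm is smaller than the vorticity by almost $T^{-2}$, up to a term coming from the data at time $T$. This controls the echoes without the resonance weights of \cite{BM,IJ2,MZ}. The growth is then removed by giving up $O(\log^{-2}T)$ of the Gevrey radius.

Section \ref{S:pre} sets up the equations and the weights. Sections \ref{S:Ray} and \ref{S:surf} treat the Rayleigh equation and the surface. Section \ref{S:NL} proves the main a priori estimate, and Section \ref{S:con} constructs the solutions by a degree argument.

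Several tools are borrowed. Coordinates adapted to the mean flow come from \cite{BM,IJ2}, and the transport estimate with decreasing radius from \cite{LO,BM}. Limiting absorption is used as in \cite{WZZ,Jia}. Reading the regularity of a profile as the decay of its moments is central in \cite{MV}. Arclength variables for capillary problems are due to \cite{HLS}; see also \cite{Am}.

\medskip
{\bf Notation}: $\la t\ra=(1+t^2)^{1/2}$. The mean of a periodic function is $\av f$, and $f_k$ is its $k$-th Fourier coefficient. Constants in $\ls$ depend only on the parameters fixed in Theorem \ref{T:main}. A norm without subscript is the $L^2$ norm.

\section{Preliminaries}\label{S:pre}

Extend $U$ to a $\CG^{s_1}$ function on $\R$ with $\inf U'>0$, $U=by$ on $[-4d,d]$, and $U'=1$ for large $|y|$. Coefficients such as $U''$ in the vorticity equation still denote their restrictions to $J$. Fix $\CG^{s_1}$ cutoffs with $\chi_0=1$ near $J$, $\chi=1$ on $\operatorname{supp}\chi_0$, and $\operatorname{supp}\chi\subset[-h+3d,-3d]$.

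\subsection{The equations in arclength variables}

The unknowns are $\omega$, supported in $\T\times J$ with zero integral, and two small real functions $\theta(\alpha),p(\alpha)$ on $\T$ with zero mean. The surface $Z=X+iY=\alpha+\zeta(\alpha)$ is defined by
\[
Z_\alpha=e^{i\theta}/\av e^{i\theta},\qquad \av(X-\alpha)=0,\qquad \av(YX_\alpha)=0,\qquad \ell:=|Z_\alpha| .
\]
From now on $p$ stands for $u\cdot Z_\alpha$, and $\eta_k:=\theta_k/(ik)$. These agree to first order with the quantities in \eqref{E:lin}.

Let $u=(U,0)+u'$, where $u'$ is generated by the periodic Biot--Savart law from $\omega$, a vortex sheet $\gamma\,d\alpha$ of zero mean on $Z$, and their odd reflections across $y=-h$. Put
\[
\Omega_k=\int\omega_k\big(e^{|k|y}-e^{-|k|(y+2h)}\big)dy,\qquad 1+Q(\alpha,\alpha')=\frac{e^{iZ(\alpha)}-e^{iZ(\alpha')}}{e^{i\alpha}-e^{i\alpha'}} .
\]
Use the Plemelj formula, and expand the kernel $\frac1{4\pi i}\cot\frac{z-z'}2$ in a geometric series for the sources lying below the surface. The trace from below is then
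\be\label{E:trace}
(u_1'-iu_2')Z_\alpha=\Pi_-\gamma+\frac{\p_\alpha}{2\pi i}\int_\T\log(1+Q)\,\gamma(\alpha')d\alpha'+Z_\alpha\sum_{k\ge1}e^{ikZ}\Big(e^{-2kh}\av(\gamma e^{-ik\bar Z})-\Omega_k\Big),
\ee
where $\Pi_-$ projects to negative frequencies. The right side has zero mean. The density $\gamma$ and the normal velocity $N$ are determined by
\be\label{E:pN}
p-i\ell N=bYZ_\alpha+(u_1'-iu_2')Z_\alpha .
\ee
Define $\sT$ by $\sT_\alpha=\theta_\alpha N-\av(\theta_\alpha N)$ and $\av\operatorname{Re}((\sT+iN)Z_\alpha)=0$. The evolution equations are
\begin{gather}
\p_t\omega+u\cdot\nabla\omega=U''u_2,\label{E:vor}\\
\p_t\theta=\frac{N_\alpha+\theta_\alpha\sT-\av(\theta_\alpha\sT)}\ell,\qquad
\p_tp=\p_\alpha\Big(\frac{\sigma\theta_\alpha}\ell-gY+\frac{p\sT}\ell+\frac{N^2}2-\frac{p^2}{2\ell^2}\Big).\label{E:surf}
\end{gather}

\begin{lemma}\label{L:equiv}
A smooth solution of \eqref{E:vor}--\eqref{E:surf} with $\theta$ small gives a solution of \eqref{E:Euler}.
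\end{lemma}

\begin{proof}
Let $f=Z_t-(\sT+iN)Z_\alpha/\ell$. By the definition of $\sT$ and the $\theta$ equation, $f_\alpha$ is a constant multiple of $Z_\alpha$. By periodicity $f$ is constant in $\alpha$. The normalizations of $X$ and $\sT$ give $\operatorname{Re}f=0$. The identities $\av(YX_\alpha)=\av N=0$ give $\operatorname{Im}f=0$. So the kinematic condition holds.

By \eqref{E:vor}, $\p_tu+u\cdot\nabla u$ is curl free. Its circulation on the bottom vanishes, since that of $u'$ equals $\int\omega+\int\gamma=0$ at all times. Hence it equals $-\nabla(P+gy)$ for a periodic $P$. As $Z_t-u$ is tangential,
\[
\p_t(u\cdot Z_\alpha)=\p_\alpha\big(-P-gY+u\cdot Z_t-\tfrac12|u|^2\big).
\]
Comparing with \eqref{E:surf} gives $P=-\sigma\theta_\alpha/\ell$ on the surface, after adding a function of $t$ to $P$.
\end{proof}

In the {\it truncated system}, $\theta$ and $p$ contain only the frequencies $|k|\le K$, and the right sides of \eqref{E:surf} are projected to these frequencies.

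For both systems, on $\T\times\operatorname{supp}\chi$ we have $u=(\bar u-\psi_y,\psi_x)$, where $\av\psi=0$ and $\bar u=U-\int_{-h}^y\av\omega$. Let $\psi_k^{lin}$ solve \eqref{E:ell}. We define the remainders $\sr_k=(\sr_k^0,\sr_k^1,\sr_k^2)$ by
\be\label{E:rem}
\chi\psi_k=\chi\psi_k^{lin}+\sr_k^0\Sigma_k,\qquad \p_t\eta_k=ik\psi_k^{lin}(0)+\sr_k^1,\qquad \p_tp_k=-ikg_k\eta_k+\sr_k^2,
\ee
where $\Sigma_k=\chi\sinh(|k|(y+h))/\cosh kh$. In the truncated system we set $\sr^1_k=\sr_k^2=0$ for $|k|>K$, where the last two equations are not used. By the Green's function of the half strip, $\sr_k^0$ is a bounded multiple of the difference between $\av(\gamma e^{-ikX-|k|Y})$ and its linear part.

\subsection{Coordinates and weights}

Composition with $U^{-1}$ preserves the class $\CG^s$. So we may fix $\lambda\in(0,1]$ such that the data in Theorem \ref{T:main} have radius $\lambda$, with norm $\ls\ve$, in the variables $(x,U(y))$. Put
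\[
\varsigma=(1-s)/4,\qquad \lambda_b=(1-2\varsigma)\lambda,\qquad \lambda_c=(1-3\varsigma)\lambda>s\lambda .
\]
A {\it frame} is a function $V\in\CG^{s_1}$ with $V'>0$ and $V=U$ outside $J$. In a frame we use the coordinates $(x,v)=(x,V(y))$, with dual variables $(k,\xi)$. Then $\p_y=q\p_v$, where $q=V'\circ V^{-1}$. The norm of $H^r$ has the symbol $(1+k^2+\xi^2)^{r/2}$, also on a single Fourier mode. For functions of $v$ let
\[
|f|_\mu=\int\la\xi\ra^8e^{\mu|\xi|^s}|\hat f|\,d\xi,\qquad [f]_\mu=\|\la\xi\ra^3e^{\mu|\xi|^s}\hat f\| .
\]
The first is an algebra norm, which we extend to constants. The frame is {\it $\mu$-admissible} if $|q-q_U|_\mu\le\ve_1$, where $q_U=U'\circ U^{-1}$ and $\ve_1$ is a small fixed number. In that case $|q^{\pm1}|_\mu\ls1$ and $|V^{-1}-U^{-1}|_\mu\ls\ve_1$.

The vector fields $D=(\p_x,\p_v+t\p_x)$ commute with $\p_t+v\p_x$ and have the frequency $\bk=(k,\xi+kt)$. Set
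\[
w=\omega+V'-U',\qquad m=\bar u-V,\qquad \tp=\chi\psi,\qquad \BB=(m-qD_2\tp,\ q\tp_x).
\]
Both $w$ and $m$ are supported in $\T\times J$. Equation \eqref{E:vor} and its $x$-average give
\be\label{E:w}
w_t+vw_x=V''\tp_x-\CN,\qquad \CN=\BB\cdot Dw,\qquad qm_v=-\av w,\qquad m_t=\chi_0q\,\p_v\av(q\tp_x\tp_v).
\ee
With $\tilde u=(m-q\tp_v,\tp_x)$ we also have the divergence form
\be\label{E:Rey}
\CN=\chi_0\big((\p_x^2-\p_y^2)(\tilde u_1\tilde u_2)+\p_x\p_y(\tilde u_2^2-\tilde u_1^2)\big).
\ee

For $M\ge1$ and $0\le\mu\le\lambda$ define the Fourier multipliers
\[
R=(M^2+|\bk|^2)^{1/2},\qquad A^{\mu,M}=e^{\mu R^s},
\]
and the norms
\[
\|f\|_\mu=\|A^{\mu,1}f\|,\qquad \|f\|_{\mu,2}=\|A^{\mu,1}f\|_{H^2},\qquad \|f\|_*=\|\la D\ra^8f\|_{s\lambda}.
\]
For a fixed $M$, $A^{\mu,M}$ is comparable to $A^{\mu,1}$. We write $A_k$ for the value of a multiplier $A$ at $(k,\xi)=(k,0)$.

\begin{lemma}\label{L:weight}
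Let $A=A^{\mu,M}$. The following hold uniformly in $t$, $\mu$ and $M$.
\begin{enumerate}
\item $\|A(f_1f_2)\|\ls\|f_1\|_*\|Af_2\|+\|f_2\|_*\|Af_1\|$.
\item If $f=f(v)$, then $AfA^{-1}-f$ has norm $\ls M^{s-1}|f|_\mu$ on $H^r$, $|r|\le3$, and in the norm $\|R^{-s/2}\cdot\|$. The same bound holds with $f'$ in place of $f$ in the operator.
\item On the $k$-th mode, $k\neq 0$, we have $\|(A/A_k)^{\pm1}f-f\|_{H^2}\ls M^{s-1}k^2[f]_\mu$. Hence
\[
\|Af\|_{H^2}\ls k^2A_k[f]_\mu,\qquad \Big|\int w_kf\,dv\Big|\ls k^2A_k^{-1}[f]_\mu\|Aw\|_{H^{-2}} .
\]
\item Let $\Lambda^2=\kappa_0+\kappa_1R^s$ with $\kappa_0>0$ and $\kappa_1\ge0$. For real $\BB$ and $f$,
\[
|\la A(\BB\cdot Df),Af\ra|\ls\|\BB\|_*\|R^{s/2}Af\|^2+\|f\|_*\|\Lambda^{-1}A\BB\|\,\|\Lambda Af\| .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Since $R$ is $1$-Lipschitz,
\[
R(\bk+\bk')^s\le R(\bk)^s+\min\big\{|\bk'|^s,\ s|\bk'|R(\bk)^{s-1}\big\}.
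\]
If $|\bk'|\le|\bk|$, this gives $A(\bk+\bk')\le A(\bk)e^{s\lambda|\bk'|^s}$, and (1) follows from Young's inequality. For all $\bk'$ it gives $|A(\bk+\bk')/A(\bk)-1|\ls M^{s-1}|\bk'|e^{\mu|\bk'|^s}$. Together with Peetre's inequality, this proves (2) and (3).

In (4), an integration by parts bounds $\la\BB\cdot DAf,Af\ra$ by the first term. In the commutator, let $\bk'$ and $\bk$ be the frequencies of $\BB$ and $f$. If $|\bk'|\le|\bk|$, then
\[
|A(\bk+\bk')-A(\bk)|\,|\bk|\ls A(\bk)R(\bk)^{s/2}R(\bk+\bk')^{s/2}\la\bk'\ra^2e^{s\lambda|\bk'|^s},
\]
which gives the first term. If $|\bk'|>|\bk|$, then $A(\bk+\bk')+A(\bk)\ls A(\bk')e^{s\lambda|\bk|^s}$ and $\Lambda(\bk')\ls\la\bk\ra\Lambda(\bk+\bk')$. This gives the second term.
\end{proof}

\begin{lemma}\label{L:comp}
Let $\delta>0$ be small, $\lambda_b+3\delta\le\nu\le\lambda$, and $\Phi(v)=v+\tilde m(v)$ with $\iota:=\la t\ra\|\tilde m\|_\nu\le\delta^{20}$. For compactly supported $\tilde m,f\in\CG^{s_1}$,
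\[
\|f\circ\Phi^{\pm1}\|_{\nu-2\delta}\le(1+C\iota)\|f\|_\nu .
\]
If $f=f(v)$, then also $\|f\circ\Phi^{\pm1}-f\|_{\nu-3\delta}\ls\delta^{-2}\|\tilde m\|_\nu\|f\|_\nu$.
\end{lemma}

\begin{proof}
The family $f_\tau=f_0(x,v+\tau\tilde m)$, $\tau\in[0,1]$, solves
\[
\p_\tau f_\tau=\beta_\tau\p_vf_\tau=\beta_\tau\,(-t,1)\cdot Df_\tau,\qquad \beta_\tau=\tilde m/(1+\tau\tilde m').
\]
A Neumann series gives $\|\beta_\tau\|_{\nu-\delta}\ls\|\tilde m\|_\nu$. Run this equation in either direction of $\tau$, with a radius decreasing from $\nu-\delta$ at speed $\delta$. Apply Lemma \ref{L:weight}(4) with $M=1$ and $\Lambda=1$. Its first term is absorbed because $\iota\ll\delta$, and its second is $\ls\iota\|Af_\tau\|^2$. This proves the first bound. The second follows by integrating the equation.
\end{proof}

\section{Analysis of the Rayleigh equation}\label{S:Ray}

In this section $V$ is a $\mu$-admissible frame and $A=A^{\mu,M}$, where $M\ge M_0$ for a large constant $M_0$. We replace $U$ by $V$ in \eqref{E:lin}--\eqref{E:a}, and write $a_k^\pm[V]$ when the frame matters. Note that $w_k=\omega_k$ for $k\ne0$.

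\subsection{Non-singular modes and limiting absorption}

\begin{lemma}\label{L:Ray}
If $\ve_1$ is small, the following hold uniformly in $k\ne0$ and $V$.
\begin{enumerate}
\item There are simple real zeros $c^\pm$ of $\mathbf F$, continuous in $V$, with $\operatorname{dist}(c^\pm,U(J))\gtrsim1$ and
\[
|c^\pm|+|c^\pm|^{-1}+|c^+-c^-|^{-1}\ls|k|^{1/2}.
\]
The pair $(\eta_k,p_k)$ is a linear function of $I_k^\pm(w_k)-a_k^\pm$, with coefficients polynomially bounded in $k$.
\item $|I_k^\pm(w_k)|+|\Omega_k|\ls e^{-d|k|}A_k^{-1}\|Aw\|_{H^{-2}}$.
\item For the truncated system and $|k|\le K$,
\be\label{E:aeq}
(\p_t+ikc^\pm)a_k^\pm=-I_k^\pm(\CN_k)+O(k^2|\sr_k|).
\ee
\item We have $\tp=\BG w+\psi^e$, where $\BG$ is time independent and diagonal in $k\neq0$. For $-2\le r\le0$,
\begin{gather}
\|\BG\|_{H^r\to H^{r+2}}\ls1,\qquad \|A\BG A^{-1}-\BG\|_{H^r\to H^{r+2}}\ls M^{s-1},\label{E:G}\\
\|A\psi^e\|_{H^2}\ls\sup_kA_k\big(|a_k^+|+|a_k^-|+|\sr_k^0|\big).\label{E:ext}
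\end{gather}
\item On the $k$-th mode and for $c\notin\R$,
\[
\|(v-c)^{-1}\|_{H^1\to H^{-1}}\ls|k|^{-1},\qquad \big\|\big(1-\BG V''(v-c)^{-1}\big)^{-1}\big\|_{H^1\to H^1}\ls1 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For each fixed $k$, simple real zeros persist under small changes of $V$. Let $|k|$ be large and $c$ be at a fixed distance from $U(J)$. Let $\phi_0=\sinh k(y+h)/\sinh kh$. The integral equation for $\phi$ with $\phi(-h)=0$, $\phi(0)=1$ is a contraction in the norm $\sup e^{-|k|y}|\phi|$. Hence $|\phi|\ls e^{|k|y}$ and
\[
\phi'(0)=k\coth kh+\int\frac{V''\phi\phi_0}{V-c}\,dy=k\coth kh+O(e^{-8d|k|}).
\]
By Rouch\'e's theorem there are two simple real zeros $c^\pm=\pm(g_k/|k|)^{1/2}(1+o(1))$. They tend to $\pm\infty$ if $\sigma>0$ and to $0$ if $\sigma=0$, so they stay away from $U(J)$. Finally
\[
c^\pm(I_k^\pm-a_k^\pm)=(g_k/c^\pm-b)\eta_k+p_k,
\]
and this system has determinant $g_k(1/c^+-1/c^-)$.

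(2) On nonzero modes, $\Delta=\p_x^2+(q\p_v)^2$ is the flat Laplacian on $\T\times\R$. So it is an isomorphism $H^{r+2}\to H^r$ for $-2\le r\le1$. By Lemma \ref{L:weight}(2) and a Neumann series,
\be\label{E:Delta}
\|A\Delta^{-1}A^{-1}-\Delta^{-1}\|_{H^r\to H^{r+2}}\ls M^{s-1}.
\ee
Next,
\be\label{E:exp}
[\chi e^{|k|y}]_\mu+[\chi e^{-|k|(y+h)}]_\mu\ls e^{-2d|k|}.
\ee
For $V=U$ this holds with $5d/2$ in place of $2d$, by Fa\`a di Bruno's formula and $s_1>s$. In general there is an extra factor $e^{\pm|k|(V^{-1}-U^{-1})}$, whose norm $|\cdot|_\mu$ is $\ls e^{C\ve_1|k|}$.

The eigenfunction satisfies $\phi=\Delta^{-1}\big(V''\phi/(v-c)\big)+O(1)e^{|k|y}+O(1)e^{-|k|(y+h)}$. Take $t=0$ and $M=M_0$. Then \eqref{E:Delta} and \eqref{E:exp} give $\|A\chi\phi\|_{H^3}\ls\|A\chi\phi\|_{H^1}+e^{-3d|k|/2}$. The $H^1$ term is absorbed on the left, except for a bounded set of $(k,\xi)$, where it is $O(1)$. So $[\chi\phi^\pm]_\mu\ls e^{-3d|k|/2}$. Now (2) follows from Lemma \ref{L:weight}(3), with a cutoff near $U(J)$ inserted in front of $(v-c^\pm)^{-1}$.

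(3) For the linear system, Green's identity gives
\[
(\p_t+ikc)I=-ik\big(\psi'(0)-\psi(0)\phi'(0)\big).
\]
Using the other equations and $c\phi'(0)=g_k/c-b$, we get $(\p_t+ikc)a=0$. Inserting the source terms in \eqref{E:w} and \eqref{E:rem} gives \eqref{E:aeq}.

(4) The function $\psi_k^{lin}$ is $\Delta^{-1}w_k$ plus a combination of $e^{|k|y}$ and $e^{-|k|(y+h)}$. The coefficients are linear in $b\eta_k-p_k$ and in the integrals of $w_k$ against the same two exponentials. Eliminate $(\eta_k,p_k)$ by (1), and put the terms containing $a_k^\pm$ and $\sr_k^0$ in $\psi^e$. They are multiples of $\Sigma_k$. What remains is $\BG$, the sum of $\chi\Delta^{-1}\chi_0$ and boundedly many rank one operators whose factors are exponentially small in $[\cdot]_\mu$. So \eqref{E:G} and \eqref{E:ext} follow from \eqref{E:Delta} and Lemma \ref{L:weight}(2,3).

(5) The Fourier transform of $(v-c)^{-1}$ is bounded uniformly in $c$, and $\|\hat f\|_{L^1}\ls|k|^{-1/2}\|f\|_{H^1}$. This gives the first bound, and with it the second for large $|k|$.

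For the finitely many remaining $k$, the operator depends continuously on $V$, uniformly in $c$, so we may take $V=U$. The map $U''(v-c)^{-1}:H^1\to H^{-3/4}$ is norm continuous in $c$ up to either side of $\R$, and it vanishes at $c=\infty$. Also $\BG:H^{-3/4}\to H^1$ is compact. It is therefore enough to exclude a kernel for $c$ in each closed half plane.

Let $f$ be in the kernel and put $w=U''f/(v-c)$, understood as a boundary value for real $c$. Define $(\eta,p)$ by $a^\pm=0$, and $\psi$ by \eqref{E:ell}, so that $f=\chi\psi$. Then $e^{-ikct}(w,\eta,p)$ solves the first equation in \eqref{E:lin}. By the computation in (3), the errors in the other two equations are annihilated by both $a^\pm$. By (1) they vanish. Hence $\psi$ solves \eqref{E:Ray}.

Suppose $c=U(y_c)\in U(J)$. Pair the equation with $\bar\psi$ and take imaginary parts, to get $U''(y_c)|\psi(y_c)|^2=0$. Then $w\in L^2$ by Hardy's inequality, so $\psi\in H^2$, and $\psi=0$ by ({\bf S}).

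Otherwise $\psi\ne0$ forces $c=c^\pm$, and we may take $\psi=\phi^\pm$, $\eta=-1/c$, $p=-g_k/c^2$. For this eigenvector, with the normalization $\phi(0)=1$ kept for nearby $c$,
\[
a^\pm=\int\frac{U''\phi^2}{(U-c)^2}\,dy+\frac{2g_k}{c^3}-\frac b{c^2}=\p_c\Big(\phi'(0)-\frac{g_k-bc}{c^2}\Big).
\]
This is nonzero because the zero is simple. It contradicts $a^\pm=0$.
\end{proof}

\subsection{The non-homogeneous linear problem}

The next estimate accepts a source in $H^{-2}$, at the cost of a power of a small damping rate $\kappa$.

\begin{lemma}\label{L:lin}
Let $0<\kappa\le1$. Suppose $w_t+vw_x=V''\tp_x-\CN$ and $\tp=\BG w+\psi^e$ on $[T,t_1]$. Then
\[
e^{-\kappa(t_1-T)}\|A\tp(t_1)\|\ls\kappa^{-5}\Big(\|Aw(T)\|+\sup_{T\le t\le t_1}e^{-\kappa(t-T)}\big(\|A\CN\|_{H^{-2}}+\|A\psi^e\|\big)\Big).
\]
\end{lemma}

\begin{proof}
Only nonzero modes matter. Normalize the quantity in parentheses to be $1$. Let $\CS f(t)=\int_T^te^{-(t-\tau)v\p_x}f(\tau)d\tau$, which commutes with $A$, and let $\CK=\BG\CS V''\p_x$. Then
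\[
\tp=\psi^1+\CK\tp,\qquad \psi^1=\BG\big(e^{-(t-T)v\p_x}w(T)-\CS\CN\big)+\psi^e .
\]
The norm of $e^{-\tau v\p_x}$ on $H^{-2}$ is $\ls\la\tau\ra^2$. So $\|A\psi^1(t)\|\ls\kappa^{-3}e^{\kappa(t-T)}$.

Let $\CL^r=L^2([T,t_1];H^r)$, with norm $\|e^{-\kappa(t-T)/2}f\|_{L^2H^r}$. The Laplace transform in $t$ turns $\CS\p_x$ into $(v-c)^{-1}$, with $k\operatorname{Im}c\ge\kappa/2$. By Lemma \ref{L:Ray}(5) and the Paley--Wiener theorem, $\CS\p_x:\CL^1\to\CL^{-1}$ and $(1-\CK)^{-1}:\CL^1\to\CL^1$ are bounded uniformly in $\kappa$. By \eqref{E:G} and Lemma \ref{L:weight}(2), $A\CK A^{-1}-\CK=O(M^{s-1})$ on $\CL^1$. So $1-A\CK A^{-1}$ also has a bounded inverse on $\CL^1$.

Now $\tp-\psi^1=(1-\CK)^{-1}\CK\psi^1$. Since $\p_x:L^2\to H^{-1}$ is bounded, $\|A\CK\psi^1\|_{\CL^1}\ls\kappa^{-1}\|A\psi^1\|_{\CL^0}$. Therefore $\|A\tp\|_{\CL^0}\ls\kappa^{-9/2}e^{\kappa(t_1-T)/2}$. Finally $\|A\CK\tp(t_1)\|\ls\int_T^{t_1}\|A\tp\|dt\ls\kappa^{-5}e^{\kappa(t_1-T)}$.
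\end{proof}

\section{Estimates of the free surface}\label{S:surf}

Let $\rho_0=d/10$, and put
\[
\rho(t)=\rho_0\Big(2-\frac1{1+t}\Big),\qquad \vp_*(k)=\exp\big(\rho(t)|k|+s\lambda(\la t\ra|k|)^s\big).
\]
A positive even weight $\vp(k)$ is {\it tame} if it is nondecreasing in $|k|$ and $\vp(k+l)\ls\vp(k)\vp_*(l)$ for $|l|\le|k|$. Then $\la k\ra^r\vp$ is also tame for $r\ge0$. Set
\[
\|f\|_\vp=\sum\vp(k)|f_k|,\qquad \|\Omega\|_\vp=\sum_{k\ne0}e^{\rho_0|k|}\vp(k)|\Omega_k| .
\]
Let $\ep(t)$ be the sum of the norms of $\theta$, $p$ and $\Omega$ with the weight $\la k\ra^{10}\vp_*$. Put $\vartheta=\frac12$ if $\sigma>0$, and $\vartheta=0$ if $\sigma=0$.

\begin{lemma}\label{L:nonlin}
If $\ep$ is small, then \eqref{E:pN} determines $\gamma$, and \eqref{E:surf} takes the form
\[
\p_t\theta=\ell^{-2}\p_\alpha N^{lin}+F_1,\qquad \p_tp=\sigma\ell^{-1}\theta_{\alpha\alpha}-g\theta+F_2,\qquad N_k^{lin}=ik\psi_k^{lin}(0).
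\]
Moreover $|\ell-1|+|\ell_t|\ls\ep^2$, and for every tame $\vp$,
\begin{align*}
\||\p|^\vartheta F_1\|_\vp+\|F_2\|_\vp&\ls\ep\big(\||\p|^{1+\vartheta}\theta\|_\vp+\|\p p\|_\vp+\|\Omega\|_\vp\big),\\
\vp(k)|\sr_k^0|&\ls\ep|k|e^{C\ep|k|}\big(\|\theta\|_\vp+\|p\|_\vp+\|\Omega\|_\vp\big).
\end{align*}
\end{lemma}

\begin{proof}
Tameness gives $\|f_1f_2\|_\vp\ls\|f_1\|_\vp\|f_2\|_{\vp_*}+\|f_1\|_{\vp_*}\|f_2\|_\vp$. By power series,
\be\label{E:series}
\|e^f-1\|_\vp\ls\|f\|_\vp e^{C\|f\|_{\vp_*}},\qquad \|\zeta\|_{\la k\ra\vp}\ls\|\theta\|_\vp,\qquad \|\zeta_\alpha-i\theta\|_\vp\ls\ep\|\theta\|_\vp .
\ee
Let $E$ be the right side of \eqref{E:trace} minus its value at $\theta=0$. We claim that for $0\le r\le2$,
\be\label{E:E}
\|E\|_{\la k\ra^r\vp}\ls\big(\ep+\|\gamma\|_{\la k\ra^2\vp_*}\big)\|\theta\|_{\la k\ra^r\vp}+\ep\big(\|\gamma\|_\vp+\|\Omega\|_\vp\big).
\ee

For the series in \eqref{E:trace}, write $e^{ikZ}=e^{ik\alpha}e^{ik\zeta}$. Note that $\av(\gamma e^{-ik\bar Z})-\gamma_k$ is the $k$-th coefficient of $\gamma(e^{-ik\bar\zeta}-1)$. By \eqref{E:series}, the $k$-th term obeys \eqref{E:E} with a loss $k^Ce^{C\ep k}$. This loss is absorbed by $e^{-2kh}$ and by the factor $e^{\rho_0k}$ in $\|\Omega\|_\vp$.

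For the integral, put $f=e^{i\zeta}-1$. Dividing $e^{i(n+1)\alpha}-e^{i(n+1)\alpha'}$ by $e^{i\alpha}-e^{i\alpha'}$ shows that each Fourier coefficient $Q_{j,j'}$ is $0$ or $\pm f_{j+j'}$. It vanishes unless $|j|+|j'|=|j+j'|$. Define
\[
\|Q\|_{hi}=\sum|Q_{j,j'}|\la j\ra^{r+1}\vp(j)\la j'\ra^{-2},\qquad \|Q\|_{lo}=\sum|Q_{j,j'}|\vp_*(j)\la j'\ra^2 .
\]
Then $\|Q\|_{hi}\ls\|\theta\|_{\la k\ra^r\vp}$ and $\|Q\|_{lo}\ls\ep$. These two norms obey the same product rule as above, so $\|\log(1+Q)\|_{hi}\ls\|Q\|_{hi}$. The integral term is thus bounded by $\|Q\|_{hi}\sup_{j'}\la j'\ra^2|\gamma_{j'}|$. This proves \eqref{E:E}.

At $\theta=0$, the real part of \eqref{E:trace} acts on $\gamma$ as the invertible multiplier $(1+e^{-2|k|h})/2$. So \eqref{E:E} allows us to solve \eqref{E:pN} for $\gamma$ by a Neumann series, first with the weight $\la k\ra^2\vp_*$ and then with $\vp$. The nonlinear part of $\gamma$, and $\ell N-N^{lin}$, are bounded in the weight $\la k\ra^r\vp$ by
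\[
C\ep\big(\|\theta\|_{\la k\ra^r\vp}+\|p\|_\vp+\|\Omega\|_\vp\big).
\]
The extra derivatives do not fall on $p$. This is the reason for using arclength.

From $|k|/\la k+l\ra\ls\min\{\la k\ra,\la l\ra\}$ we get $\|\sT\|_\vp\ls\ep(\|\theta\|_\vp+\|N\|_\vp)$ for all tame $\vp$. The bounds on $F_1$ and $F_2$ follow from the product rule, with $r=1+\vartheta$. The bound on $\sr_k^0$ is proved like that of the series. Finally $\ell^{-1}=|\av e^{i\theta}|$ with $\av\theta=0$, which gives the bounds on $\ell$, also for the truncated system.
\end{proof}

\begin{lemma}\label{L:back}
Let $W(t,k)>0$ be even and nondecreasing in $|k|$, and nondecreasing in $t$ for $k\ne0$. Assume $W(t,k+l)\le W(t,k)e^{s\lambda(\la t\ra|l|)^s}$ for $|l|\le|k|$. Put
\[
\vp=e^{\rho(t)|k|}W,\qquad \bn(t)=\||\p|^\vartheta\theta\|_\vp+\|p\|_\vp .
\]
If a solution of the truncated system has $\sup_{[t,t_1]}\la\tau\ra^4\ep(\tau)$ small, then
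\[
\bn(t)\ls\la t_1\ra^2\bn(t_1)+\int_t^{t_1}\la\tau\ra^2\|\Omega\|_\vp\,d\tau,\qquad Wk^2|\sr_k|\ls\ep\,(\bn+\|\Omega\|_\vp).
\]
\end{lemma}

\begin{proof}
Without $\Omega$, $F_1$ and $F_2$, the $k$-th mode solves
\[
\p_t\theta_k=\ell^{-2}\tanh(kh)(kp_k+ib\theta_k),\qquad \p_tp_k=-(g+\sigma k^2/\ell)\theta_k .
\]
The logarithmic derivative of $(g+\sigma k^2/\ell)|\theta_k|^2+\ell^{-2}k\tanh(kh)|p_k|^2$ is $O(|\ell_t|)$, which is integrable. So the propagator is $\ls1+|k||\tau-t|$ in the norm $|k|^\vartheta|\theta_k|+|p_k|$. For $\sigma>0$ this is immediate. For $\sigma=0$ the energy bounds $p_k$, and one integrates the equation of $|\theta_k|$.

For $t\le\tau$ we have $\rho(\tau)-\rho(t)\gtrsim(\tau-t)\la\tau\ra^{-2}$. Hence
\[
(1+|k|(\tau-t))\frac{\vp(t,k)}{\vp(\tau,k)}\ls\la\tau\ra^2e^{-|k|(\rho(\tau)-\rho(t))/2}.
\]
Let $\bn_1$ be $\bn$ with one more derivative. Duhamel's formula from $t_1$ and Lemma \ref{L:nonlin} give
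\[
\bn(t)+\int_t^{t_1}\rho'\bn_1\,d\tau\ls\la t_1\ra^2\bn(t_1)+\int_t^{t_1}\la\tau\ra^2\big(\ep\bn_1+\|\Omega\|_\vp\big)d\tau .
\]
The $\bn_1$ term on the right is absorbed, which proves the first bound. For the second, apply Lemma \ref{L:nonlin} with the tame weight $e^{\rho_0|k|/2}W$. The exponential margins absorb all powers of $k$, including those in the terms containing $\ell-1$.
\end{proof}

\section{Nonlinear estimates near shear flows}\label{S:NL}

For a large $T_0$ and $0\le j\le n$ let
\[
T_j=2^jT_0,\qquad I_j=[T_j,4T_j],\qquad V_j=\bar u(T_j),\qquad T_*=4T_n .
\]
Also let $I_{-1}=[0,T_0]$ and $V_{-1}=U$. We write $w_j,m_j,q_j$ for the quantities in the frame $V_j$, and drop the index when it is fixed. Define
\[
\CE=\max_{-1\le j\le n}\Big(|q_j-q_U|_{\lambda_b}+\sup_{t\in I_j}\|w_j(t)\|_{\lambda_b}\Big).
\]
We impose the terminal condition
\be\label{E:term}
a_k^\pm[V_n](T_*)=0,\qquad 1\le|k|\le K .
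\ee

\begin{proposition}\label{P:main}
There exist $T_0,n_0,\ve_*,C>0$ such that the following holds for $n\ge n_0$ and $K\ge T_*$. Suppose a solution of the truncated system on $[0,T_*]$ has $\CG^{s_1}$ vorticity supported in $\T\times J$. Suppose it satisfies \eqref{E:term}, $\CE\le\ve_*$, and $\|\omega(0)\|_\lambda\le\ve_*$. Then $\CE\le C\|\omega(0)\|_\lambda$.
\end{proposition}

The $\CG^{s_1}$ regularity is used only to know that all norms are finite. In this section the constants in $\ls$ are independent of $T_0$, $j$, $n$ and $K$.

\subsection{Decay in low norms}

\begin{lemma}\label{L:low}
Let $\bn$ be defined with $W=e^{\lambda_c(\la t\ra|k|)^s}$. For $t\in I_j$, $j\ge-1$, and some $c_0>0$,
\begin{gather*}
\bn+\sup_kW\big(|a_k^\pm[V_j]|+|\sr_k|\big)\ls\CE,\qquad \ep\ls\CE e^{-c_0t^s},\\
\|\tp\|_*+\|D\tp\|_*\ls\CE\la t\ra^{-2},\qquad \|\tp_v\|_*\ls\CE\la t\ra^{-1}.
\end{gather*}
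For $j\ge0$ we also have $\|m\|_*+\|\BB\|_*\ls\CE T_j^{-2}$ and $\|\tilde u\|_*\ls\CE T_j^{-1}$. The bounds in $\|\cdot\|_*$ remain true with any fixed number of additional derivatives $D$.
\end{lemma}

\begin{proof}
Lemma \ref{L:Ray}(2) gives $|I_k^\pm|+|\Omega_k|\ls\CE e^{-d|k|-\lambda_b(\la t\ra|k|)^s}$. As $\lambda_b>\lambda_c$, we get $\|\Omega\|_\vp\ls\CE e^{-c_0t^s}$. By \eqref{E:term} and Lemma \ref{L:Ray}(1), also $\bn(T_*)\ls\CE e^{-c_0T_*^s}$. As $\lambda_c>s\lambda$, we have $\ep\ls e^{-c_0t^s}(\bn+\|\Omega\|_\vp)$. Lemma \ref{L:back} and a continuity argument backward from $T_*$ now give the first line.

By Lemma \ref{L:Ray}(4), $\|\tp\|_{\lambda_c,2}\ls\CE$. For $k\ne0$ we have $\la t\ra\ls\la(k,\xi)\ra\la\bk\ra$. The margin $\lambda_c>s\lambda$ absorbs powers of $\bk$, and $\p_v=D_2-t\p_x$. This gives the second line. For $j\ge0$, $m(T_j)=0$ and \eqref{E:w} gives $\|m_t\|_*\ls\CE^2T_j^{-3}$. The remaining bounds follow.
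\end{proof}

\subsection{High norms on a dyadic interval}

Fix $j\ge0$ and put
\[
T=T_j,\qquad \kappa=T^{2s-2},\qquad M=\kappa T=T^{2s-1},\qquad \delta=\delta_j=(\log T)^{-2}.
\]
Define $\lambda_0=(1-\varsigma/2)\lambda$ and $\lambda_{j+1}=\lambda_j-8\delta_j$. For $T_0$ large, all $\lambda_j$ exceed $(1-\varsigma)\lambda$. Let $I_j^+=[T,2T]$ for $j<n$, and $I_n^+=I_n$. In this and the next subsection we assume that
\be\label{E:ind}
V_j\ \text{ is $\lambda_j$-admissible},\qquad \se:=\CE+\|w_j(T_j)\|_{\lambda_j}\le1 .
\ee

\begin{lemma}\label{L:high}
Let $\nu'=\lambda_j-\delta$. On $I_j^+$,
\[
\|w\|_{\nu'}+\|\tp\|_{\nu',2}+\sup_ke^{\nu'(\la t\ra|k|)^s}\big(|a_k^\pm|+|\sr_k^0|\big)\ls e^{4M}\se .
\]
\end{lemma}

\begin{proof}
Let $\mu(t)$ decrease linearly from $\lambda_j$ to $\nu'$ on $I_j^+$. If $j<n$, let it continue linearly to $\mu(4T)=\lambda_c$. Then $\delta/(3T)\le-\mu'\le s\mu/(4t)$. Define
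\[
A(t)=e^{-\kappa(t-T)}A^{\mu(t),M},\qquad \Lambda^2=\kappa+|\mu'|R^s,\qquad \sd=e^{2\lambda M^s}\se .
\]
At $\xi=0$ and $k\ne0$ we have $R^2=M^2+\la t\ra^2k^2\le2k^2t^2$. Therefore
\be\label{E:grow}
\p_t\log A_k\ge\frac{s\mu R^s}{4t}-\kappa\ge\kappa ,
\ee
because $\kappa\ll T^{s-1}$. This is the dichotomy. With suprema over $I_j$, set
\[
\CW=\sup\|Aw\|,\qquad \CP=\sup\|A\tp\|,\qquad \CQ=\sup\|A\CN\|_{H^{-2}},\qquad \CH=\sup_{t,k}A_k\big(|a_k^+|+|a_k^-|+|\sr_k^0|\big).
\]

{\it Step 1: the nonlinearity.} Lemma \ref{L:Ray}(4) gives $\|A\tp\|_{H^2}\ls\CW+\CH$. For $m$ we use $m_v=-\av w/q$ where $|\xi|\ge M$, and $A\le e^{2\lambda M^s}$ where $|\xi|\le M$. This gives $\|Am\|\ls\CW/M+\sd$. By \eqref{E:Rey}, Lemma \ref{L:weight}(1,2) and Lemma \ref{L:low},
\[
\|A\CN\|_{H^{-2}}\ls\|A(\tilde u\otimes\tilde u)\|\ls T^{-1}\|A\tilde u\| .
\]
Interpolating for $\|A\tp\|_{H^1}$, we obtain
\be\label{E:1}
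\CQ\ls T^{-1}\big(\CP^{1/2}(\CW+\CH)^{1/2}+\CW/M+\sd\big).
\ee

{\it Step 2: the surface.} By \eqref{E:grow}, Lemma \ref{L:back} applies with $W=A_k$. By Lemma \ref{L:Ray}(2), $\|\Omega\|_\vp\ls\CW$. If $j<n$, then $A_k(4T)\le e^{\lambda M^s}e^{\lambda_c(\la4T\ra|k|)^s}$. So by Lemma \ref{L:low}, $\bn$ and $A_k|a_k^\pm|$ are $\ls\sd$ at $t=4T$. If $j=n$, then \eqref{E:term} gives $\bn(4T)\ls\CW$.

In both cases $\bn\ls T^3(\CW+\sd)$ on $I_j$. Since $\ep\ls e^{-c_0T^s}$, it follows that $A_kk^2|\sr_k|\ls T^{-20}(\CW+\sd)$.

For $|k|\le K$ we integrate \eqref{E:aeq} backward from $4T$, using \eqref{E:grow} and Lemma \ref{L:Ray}(2). For $|k|>K$ we have $a_k^\pm=I_k^\pm(w_k)$, so $A_k|a_k^\pm|\ls e^{-dT}\CW$. Together,
\be\label{E:2}
\CH\ls\kappa^{-1}\CQ+T^{-10}\CW+\sd .
\ee

{\it Step 3: the stream function.} For each $t_1\in I_j$ apply Lemma \ref{L:lin} with the constant radius $\mu(t_1)$, which is at most $\mu(t)$ for $t\le t_1$. As $\|Aw(T)\|\ls\sd$,
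\be\label{E:3}
\CP\ls\kappa^{-5}(\CQ+\CH+\sd).
\ee

{\it Step 4: the vorticity.} From \eqref{E:w},
\[
\tfrac12\tfrac d{dt}\|Aw\|^2+\|\Lambda Aw\|^2=\la A(V''\tp_x),Aw\ra-\la A(\BB\cdot Dw),Aw\ra .
\]
Apply Lemma \ref{L:weight}(4). Its first term is absorbed because $\|\BB\|_*\ls T^{-2}\ll|\mu'|$. Since $\Lambda^2\ge\kappa$ and $\Lambda^2\gtrsim\delta R^s/T$, we get
\[
\CW\ls\sd+\kappa^{-1/2}\sup\Big(\kappa^{-1/2}\|Am\|+(T/\delta)^{1/2}\|R^{1-s/2}A\tp\|\Big).
\]
Now $R\ls T\la(k,\xi)\ra$ and $1-s/2\le0.505$. So the last term is $\ls T^{1.01}\|A\tp\|_{H^{0.6}}$, and
\be\label{E:4}
\CW\ls\kappa^{-1}(\CW/M+\sd)+\kappa^{-1/2}T^{1.01}\CP^{0.7}(\CW+\CH)^{0.3}.
\ee

{\it Step 5.} We have $\kappa^{-1}\le T^{0.02}$ and $M\ge T^{0.98}$. Put $\bar\CW=\CW+T^3\sd$. From \eqref{E:1}, \eqref{E:2} and $\CP\ls\CW+\CH$ we get $\CH\ls\bar\CW$. Then \eqref{E:1}--\eqref{E:3} give
\[
\CP\ls T^{0.12}\CQ+T^{-2}\bar\CW\ls T^{-0.88}(\CP\bar\CW)^{1/2}+T^{-1.86}\bar\CW .
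\]
Hence $\CP\ls T^{-1.76}\bar\CW$. Inserting this in \eqref{E:4} gives $\CW\ls T^{-0.2}\bar\CW$. For $T_0$ large we conclude $\CW+\CH\ls T^3\sd\le e^M\se$. Finally $A\ge e^{-3M}A^{\nu',1}$ on $I_j^+$.
\end{proof}

\subsection{Removing the growth and changing the frame}

\begin{lemma}\label{L:step}
Let $\nu=\lambda_j-2\delta$. On $I_j^+$,
\be\label{E:nu}
\|w(t)\|_\nu\le(1+CT^{s-1})\|w(T)\|_{\lambda_j}+CT^{-5}\se,\qquad \|m(t)\|_\nu\ls T^{s-2}\se .
\ee
If $j<n$, then
\be\label{E:next}
\|w_{j+1}(T_{j+1})\|_{\lambda_{j+1}}\le(1+CT^{s-1})\|w_j(T_j)\|_{\lambda_j}+T^{-1/2}\se,\qquad |q_{j+1}-q_j|_{\lambda_{j+1}}\le T^{-1/2}\se .
\ee
Moreover, on $[2T,4T]$,
\be\label{E:half}
\|w_j\|_{\lambda_b}\ls\|w_{j+1}\|_{\lambda_{j+1}-2\delta_{j+1}}+T^{-1/2}\se .
\ee
\end{lemma}

\begin{proof}
Let $L=T^s$. Since $s^2>2s-1$, we have $\delta L^s\gg M$. By Lemma \ref{L:high}, the parts of $w$ and $\tp$ with $|\bk|>L$ are $O(T^{-20}\se)$ in $\|\cdot\|_\nu$ and $\|\cdot\|_{\nu,2}$ respectively. This remains true with any fixed number of derivatives $D$. By Lemma \ref{L:high} and \eqref{E:ext}, also $\|\psi^e\|_{\nu,2}\ls T^{-20}\se$.

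Put $\mathsf x(t)=\sup_{[T,t]}\|w\|_\nu+T^{-5}\se$. Then $\|\tp\|_{\nu,2}\ls\mathsf x$ by \eqref{E:G}. If $k\ne0$ and $|\bk|\le L$, then $|\xi|\ge|k|T/2$. Consequently
\[
\|w\|_\nu\ls\mathsf x,\qquad \|\tp\|_\nu+\|\tp_x\|_\nu\ls T^{-2}\mathsf x,\qquad \|\tp_v\|_\nu\ls T^{-1}\mathsf x,
\]
and applying $D$ to any of these functions costs a factor $L$.

Now use \eqref{E:w}, Lemma \ref{L:weight}(1,2) and Lemma \ref{L:low}. In the equation of $m$ we may replace $\p_v\av$ by $\av D_2$. We find
\[
\|m_t\|_\nu\ls LT^{-3}\mathsf x,\qquad \|m\|_\nu\ls LT^{-2}\mathsf x,\qquad \tfrac d{dt}\|w\|_\nu\ls LT^{-2}\mathsf x+\|m\|_\nu .
\]
Hence $\mathsf x(t)\le\mathsf x(T)+CT^{s-1}\mathsf x(t)$, which proves \eqref{E:nu}.

Let $\tilde m=m_j(2T)$ and $\Phi=\mathrm{id}+\tilde m$. Then $V_{j+1}=\Phi\circ V_j$, and
\be\label{E:change}
q_{j+1}\circ\Phi=q_j+q_j\tilde m',\qquad w_{j+1}(t)\circ\Phi=w_j(t)+q_j\tilde m' .
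\ee
By \eqref{E:nu}, Lemma \ref{L:comp} applies for $t\le4T$ with $\iota\ls T^{s-1}$. A derivative costs only a power of $\delta^{-1}=\log^2T$ after the radius is reduced by $\delta$. So \eqref{E:next} and \eqref{E:half} follow from \eqref{E:change}.
\end{proof}

\subsection{The initial interval and the proof of Proposition \ref{P:main}}

We first bound the amplitudes in the frame $U$. The claim is that
\be\label{E:aU}
\sup_{k,\ t\le T_*}\big(|a_k^\pm[U]|+|\sr_k^0|\big)\ls\CE^2+\CE/T_* .
\ee
In this frame the nonzero modes of $\CN$ are those of
\[
(\bar u-U)\Delta\psi_x+\psi_x\,\p_y\av\omega+\operatorname{curl}\operatorname{div}(\nabla^\perp\psi\otimes\nabla^\perp\psi).
\]
On $\operatorname{supp}\chi_0$, Lemma \ref{L:low} gives $|\psi|\ls\CE\la t\ra^{-2}$, $|\nabla\psi|\ls\CE\la t\ra^{-1}$, and $\|\bar u-U\|_{C^3}\ls\CE$. Integrating by parts twice against the kernel of $I_k^\pm$ gives $|I_k^\pm(\CN_k)|\ls\CE^2\la t\ra^{-2}$.

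In the same way $|I_k^\pm(\omega_k)|\ls e^{-d|k|}\CE\la t\ra^{-2}$. This settles $|k|>K$, and shows $|a_k^\pm[U](T_*)|\ls\CE/T_*$. By Lemmas \ref{L:back} and \ref{L:low}, $k^2|\sr_k|\ls\CE^2e^{-c_0t^s}$. Integrating \eqref{E:aeq} backward from $T_*$ proves \eqref{E:aU}.

Put $\ve'=\|\omega(0)\|_\lambda+\CE^2+\CE/T_*$. On $[0,T_0]$ use $A=A^{\mu(t),1}$ in the frame $U$, with $\mu$ decreasing linearly from $\lambda$ to $(1-\varsigma/4)\lambda$. Since $m$ has compact support, $\|Am\|\ls\|A\omega\|$, and likewise $\|\BB\|_*\ls\CE$. By Lemma \ref{L:Ray}(4) and \eqref{E:aU},
\[
\|A\BB\|+\|A(U''\tp_x)\|\le C(T_0)(\|A\omega\|+\ve').
\]
If $\ve_*\ll1/T_0$, Lemma \ref{L:weight}(4) with $\Lambda=1$ and Gronwall's inequality give $\|A\omega\|\le C(T_0)\ve'$. We pass to the frame $V_0$ by \eqref{E:change} and Lemma \ref{L:comp}, with a fixed small $\delta$. The result is
\[
\sup_{I_{-1}}\|\omega\|_{\lambda_b}+\|w_0(T_0)\|_{\lambda_0}+|q_0-q_U|_{\lambda_0}\le C(T_0)\ve' .
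\]

The sum $\sum_jT_j^{s-1}$ is small when $T_0$ is large. So \eqref{E:next} gives, by induction on $j$,
\[
\|w_j(T_j)\|_{\lambda_j}+|q_j-q_U|_{\lambda_j}\ls C(T_0)\ve'+T_0^{-1/2}\CE .
\]
For small $\ve_*$ this verifies \eqref{E:ind} at each step. By \eqref{E:nu} and \eqref{E:half}, the same bound holds for $\|w_j\|_{\lambda_b}$ on all of $I_j$. Thus
\[
\CE\ls C(T_0)\big(\|\omega(0)\|_\lambda+\CE^2+\CE/T_*\big)+T_0^{-1/2}\CE .
\]
Choose first $T_0$ large, then $\ve_*$ small and $n_0$ large. This proves the proposition. \hfill$\square$

\section{Construction of the global solutions}\label{S:con}

\subsection{The problem on a finite time interval}

Assume first that $\omega_0\in\CG^{s_1}$, and fix $n\ge n_0$ and $K\ge T_*$. The truncated system is the 2-d Euler equation for a compactly supported perturbation of the vorticity, with an additional velocity which is analytic near $\T\times J$, coupled to a finite system of ODEs. We use its classical Cauchy theory.

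Solutions are unique and depend continuously on the data. They continue as long as $(\theta,p)$ stays small and the particles starting in $\T\times J_0$ stay in the interior of $\T\times J$. The latter condition keeps $\omega$ supported in $\T\times J$. The $\CG^{s_1}$ regularity persists on finite intervals, with locally uniform bounds \cite{LO,KV}; see also the appendix of \cite{IJ1}. By interpolation, $\CE$ is continuous in the data.

Take the initial vorticity $\tau\omega_0$ with $\tau\in[0,1]$, and surface data $z=(\theta_k,p_k)_{1\le k\le K}\in\mathbb C^{2K}$. Let $\mathcal O$ be the set of $(\tau,z)$ for which the solution exists on $[0,T_*]$ and the following hold:
\begin{itemize}
\item the particles starting in $\T\times J_0$ stay in the interior of $\T\times J$;
\item $\sum\la k\ra^{10}(|\theta_k|+|p_k|)<\ve_*^{1/2}$ at all times;
\item the $V_j$ are frames, and $\CE<\ve_*$.
\end{itemize}
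This set is relatively open. On it we consider the continuous map
\[
\Theta(\tau,z)=\big(a_k^\pm[V_n](T_*)\big)_{1\le k\le K}\in\mathbb C^{2K}.
\]

At a zero of $\Theta$, condition \eqref{E:term} holds, because the solution is real. So $\CE\ls\tau\ve$ by Proposition \ref{P:main}. By Lemma \ref{L:low}, the surface is then $O(\ve)$, and particles move vertically by at most $\int\|\tp_x\|_{L^\infty}dt\ls\ve$. If $\ve_0$ is small, all three conditions hold with a uniform margin. Hence the zero set of $\Theta$ is a compact subset of $\mathcal O$. The Brouwer degree of $\Theta(\tau,\cdot)$ at $0$ is therefore independent of $\tau$.

For $\tau=0$, a zero has $\CE=0$, so $z=0$ is the only one. For small $z$ the solution is $O(|z|)$ on the fixed interval $[0,T_*]$. So \eqref{E:aeq} and the continuity of $a_k^\pm[V]$ in $V$ give
\[
\Theta(0,z)=\big(e^{-ikc^\pm T_*}a_k^\pm[U](0)\big)_{k}+o(|z|).
\]
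The linear part is invertible by Lemma \ref{L:Ray}(1), so the degree is nonzero. Hence $\Theta(1,\cdot)$ has a zero. We have found a solution of the truncated system on $[0,T_*]$ with $\omega(0)=\omega_0$ and $\CE\ls\ve$.

\subsection{Proof of Theorem \ref{T:main}}

Mollify $\omega_0$ in $(x,y)$ by nonnegative, compactly supported $\CG^{s_1}$ approximations of the identity. This keeps the integral zero and does not increase $\ve$. It enlarges $J_0$ by an arbitrarily small amount. Apply the previous subsection, and let $n\to\infty$ and $K\to\infty$ while removing the mollification.

The bounds of Lemma \ref{L:low} and \eqref{E:aU} hold uniformly, with $\CE\ls\ve$. They control all spatial derivatives on bounded time intervals, and the equations then control the time derivatives. A subsequence converges to a smooth global solution of \eqref{E:vor}--\eqref{E:surf} which satisfies the same bounds. By Lemma \ref{L:equiv} it solves \eqref{E:Euler}.

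The curve $Z$ is a graph, and $\ep\ls\ve e^{-c_0t^s}$. This gives (1). Statement (4) follows from \eqref{E:aU}, because the graph and arclength versions of $(\eta_k,p_k)$ differ by $O(\ve^2k^{-2})$.

By Lemma \ref{L:low}, $\bar u(t)-V_j=O(\ve T_j^{-2})$ on $I_j$ in every $C^r$. So $V_j$ converges to some $U_\infty$, and $\|\bar u(t)-U_\infty\|_{C^r}\ls\ve\la t\ra^{-2}$. In particular $t(V_j-U_\infty)$ is bounded in $C^r$ on $I_j$. Therefore the profiles
\[
f=\omega(t,x+tU_\infty(y),y),\qquad \varphi=\tp(t,x+tU_\infty(y),y)
\]
satisfy $\|f\|_{C^r}\ls\ve$ and $\|\varphi\|_{C^r}\ls\ve\la t\ra^{-2}$, with constants depending on $r$. By \eqref{E:vor},
\[
f_t=-(\bar u-U_\infty)f_x-\varphi_xf_y+\varphi_yf_x+U''\varphi_x=O(\ve\la t\ra^{-2})\quad\text{in }C^r .
\]
This proves (3).

The same bounds give (2) on $\T\times J$. Above and below $J$, the components of $u'$ are harmonic and $U_\infty=U$. On the surface, $u'=O(\ve e^{-c_0t^s})$ by \eqref{E:trace}. Across the bottom, $u'$ extends by reflection. The maximum principle now gives (2) in all of $\mathcal U_t$. \hfill$\square$

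\subsection{A remark on the Euler equation on a fixed 2-d channel}

With a rigid lid, Section \ref{S:surf} and the terminal condition are not needed. Then $\BG$ is the localized Dirichlet Green's operator and $\psi^e=0$. If the linearized channel flow has no eigenvalues, embedded or not, Proposition \ref{P:main} becomes an a priori estimate for the Cauchy problem. This gives a short proof, for $s\ge0.99$, of the nonlinear damping established in \cite{IJ2,MZ} for a wider range of $s$.

\begin{thebibliography}{99}
\bibitem{Am} D. Ambrose, Well-posedness of vortex sheets with surface tension, {\it SIAM J. Math. Anal.} 35 (2003).
\bibitem{BM} J. Bedrossian and N. Masmoudi, Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations, {\it Publ. Math. IH\'ES} 122 (2015).
\bibitem{BMM} M. Berti, A. Maspero and F. Murgante, Hamiltonian Birkhoff normal form for gravity-capillary water waves with constant vorticity: almost global existence, {\it Ann. PDE} 10 (2024).
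\bibitem{CS} A. Constantin and W. Strauss, Exact steady periodic water waves with vorticity, {\it Comm. Pure Appl. Math.} 57 (2004).
\bibitem{DM} Y. Deng and N. Masmoudi, Long time instability of the Couette flow in low Gevrey spaces, {\it Comm. Pure Appl. Math.} 76 (2023).
\bibitem{GP} D. Ginsberg and F. Pusateri, Long time regularity for 3d gravity waves with vorticity, arXiv:2401.10096.
\bibitem{GL} D. Guo and X. Luo, Asymptotic stability of shear flows for 2D Euler equations at Yudovich regularity, arXiv:2603.20065.
\bibitem{HIZ} S. He, S. Iyer and W. Zhao, Nonlinear inviscid damping of Couette flow with vorticity perturbations supported up to the boundary, arXiv:2610.29975.
\bibitem{HLS} T. Hou, J. Lowengrub and M. Shelley, Removing the stiffness from interfacial flows with surface tension, {\it J. Comput. Phys.} 114 (1994).
\bibitem{IT} M. Ifrim and D. Tataru, Two-dimensional gravity water waves with constant vorticity, I: cubic lifespan, {\it Anal. PDE} 12 (2019).
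\bibitem{IJ1} A. Ionescu and H. Jia, Inviscid damping near the Couette flow in a channel, {\it Comm. Math. Phys.} 374 (2020).
\bibitem{IJ2} A. Ionescu and H. Jia, Non-linear inviscid damping near monotonic shear flows, {\it Acta Math.} 230 (2023).
\bibitem{Jia} H. Jia, Linear inviscid damping in Gevrey spaces, {\it Arch. Ration. Mech. Anal.} 235 (2020).
\bibitem{KV} I. Kukavica and V. Vicol, On the analyticity and Gevrey-class regularity up to the boundary for the Euler equations, {\it Nonlinearity} 24 (2011).
\bibitem{LO} C. D. Levermore and M. Oliver, Analyticity of solutions for a generalized Euler equation, {\it J. Differential Equations} 133 (1997).
\bibitem{LinZ} Z. Lin and C. Zeng, Inviscid dynamical structures near Couette flow, {\it Arch. Ration. Mech. Anal.} 200 (2011).
\bibitem{LZ} X. Liu and C. Zeng, Capillary gravity water waves linearized at monotone shear flows: eigenvalues and inviscid damping, arXiv:2110.12604.
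\bibitem{LZ2} X. Liu and C. Zeng, On the spectra of the gravity water waves linearized at monotone shear flows, arXiv:2305.19524.
\bibitem{MZ} N. Masmoudi and W. Zhao, Nonlinear inviscid damping for a class of monotone shear flows in a finite channel, {\it Ann. of Math.} 199 (2024).
\bibitem{MV} C. Mouhot and C. Villani, On Landau damping, {\it Acta Math.} 207 (2011).
\bibitem{SZ} J. Shatah and C. Zeng, Invariant manifolds for capillary waves and a class of quasilinear PDEs, arXiv:2602.17844.
\bibitem{SSW} L. Su, Q. Su and S. Wang, Global regularity for 2D gravity water waves with two retreating point vortices, arXiv:2609.01250.
\bibitem{Su} Q. Su, Long time behavior of 2D water waves with point vortices, {\it Comm. Math. Phys.} 380 (2020).
\bibitem{Wa} E. Wahl\'en, Steady periodic capillary-gravity waves with vorticity, {\it SIAM J. Math. Anal.} 38 (2006).
\bibitem{WZZ} D. Wei, Z. Zhang and W. Zhao, Linear inviscid damping for a class of monotone shear flow in Sobolev spaces, {\it Comm. Pure Appl. Math.} 71 (2018).
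\end{thebibliography}

\end{document}
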